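\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Vect}{\mathsf{V}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
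\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Unbounded moduli of stable complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture of Piyaratne and Toda that Bridgeland semistable objects with fixed Chern character form a stack of finite type. Our stability conditions have the support property for the full numerical Grothendieck group, and boundedness fails even within one deformation class of stable objects. The main tool is a general construction which turns a stability condition without the full support property into one having it, on another variety, and keeps every stable object stable.
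\end{abstract}

\maketitle

\section*{Introduction}

This paper deals with the existence of proper moduli spaces of complexes. Let $Y$ be a smooth complex projective variety. By Lieblich \cite{Lie}, the objects of $D^b(Y)$ without negative self-extensions form an Artin stack, locally of finite type. Iwanari \cite{Iw} defined a pointwise notion of stability on Artin stacks, constructed coarse moduli spaces for stable points, and proposed the stack of complexes as a place to apply it. Simple complexes are stable in his sense, and their coarse moduli space is that of Inaba \cite{In}. A pointwise condition, however, cannot make a moduli space proper, and properness is what Iwanari's finiteness theorem for coherent cohomology requires. Likewise, the existence criterion of Alper, Halpern-Leistner and Heinloth \cite{AHH} starts from a stack which is known to be of finite type.

The global condition which was expected to supply this finiteness is Bridgeland stability \cite{Br1}. We say that a numerical stability condition $\sigma$ on $D^b(Y)$ has {\it full support} if it satisfies the support property for the whole numerical Grothendieck group. Let $\cM_\sigma(v)$ be the stack of $\sigma$-semistable objects with Chern character $v$ and a fixed phase. Toda \cite{To} proved on K3 surfaces that it is of finite type for $\sigma$ in the distinguished component. Piyaratne and Toda \cite{PT} treated threefolds, and they conjectured that $\cM_\sigma(v)$ is of finite type for every $Y$ and every $\sigma$ satisfying the support property for the lattice of Chern characters.

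Halpern-Leistner and Robotis \cite{HR} showed that proper good moduli spaces exist if the dimensions of Hom spaces are bounded in terms of mass, and conjectured that such a bound always holds. It does hold for the stability conditions recently constructed on all projective varieties (\cite{Li}, \cite{L+}), and it implies full support (\cite{Ch}). The preprint \cite{MH} gives a stability condition without a mass-Hom bound. That example does not have full support, and the conjecture is restated there for stability conditions with full support. Thus the conjecture of Piyaratne and Toda has remained open. We show that it is false.

\begin{Main}
\label{A}
There exist a smooth projective variety $Y$ with a full exceptional collection, a stability condition $\sigma$ on $D^b(Y)$ with full support, and an unbounded family of $\sigma$-stable objects with the same phase and Chern character. Moreover, for every $\tau$ in the connected component of $\sigma$ there is a class $v$ such that $\cM_\tau(v)$ is not of finite type.
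\end{Main}

In particular, no function of the mass bounds the dimensions of Hom spaces for $\sigma$. One might still hope that $\cM_\sigma(v)$ is a disjoint union of stacks of finite type, so that each deformation class has a proper moduli space. This fails too.

\begin{Main}
\label{B}
There exist a smooth projective variety $Y$, a stability condition $\sigma$ on $D^b(Y)$ with full support, and an unbounded sequence of $\sigma$-stable objects of the same phase, any two of which are joined by a finite chain of families of $\sigma$-stable objects over irreducible varieties.
\end{Main}

Both results come from a general theorem. We say that a category is {\it of curve type} if it has a semiorthogonal decomposition into derived categories of points and smooth projective curves. Examples are the derived categories of ruled surfaces and of varieties with a full exceptional collection.

\begin{Main}
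\label{C}
Let $X$ be a smooth projective variety such that $D^b(X)$ is of curve type. Let $\sigma$ be a numerical stability condition on $D^b(X)$ whose central charge $Z$ takes values in $\QQ+i\QQ$. No support property is assumed. Then there exist a smooth projective variety $Y$, a stability condition $\sigma_Y$ on $D^b(Y)$ with full support, and an exact functor
\[
F:D^b(X)\longrightarrow D^b(Y)
\]
with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $F$ preserves central charges, and sends $\sigma$-stable objects to $\sigma_Y$-stable objects of the same phase.
\item If $Z(x)=Z(x')$, then $Fx$ and $Fx'$ have the same Chern character.
\item For classical generators $G_X$ and $G_Y$ there is a constant $c$ such that $\dim\Hom^*(G_X,x)\le c\dim\Hom^*(G_Y,Fx)$ for all $x$.
\end{enumerate}
The variety $Y$ is the blow-up of a projective space along a smooth subvariety. It has a full exceptional collection if $X$ has one.
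\end{Main}

Let us describe the proof. The support property can fail only in the directions of $\ker Z$, and we remove these directions from the Grothendieck group one at a time. First we enlarge the category so that a given class in $\ker Z$ becomes the difference $[S]-[S']$ of two stable objects forming an exceptional pair. Then we identify $S$ with $S'$ by changing one side of a recollement. The identification creates new stable objects, and the main estimate (Lemma~\ref{support}) shows that they cause no new failure of the support property.

We use the gluing of t-structures of Beilinson, Bernstein and Deligne \cite{BBD}, and simple cases of the gluing of stability conditions of Collins and Polishchuk \cite{CP}. The passage from categories to varieties is a variant of Orlov's embedding theorem \cite{Or2}. To deduce Theorems A and B we apply Theorem C to the standard tilted stability conditions on surfaces (\cite{Br2}, \cite{AB}), with the ample class replaced by the strictly nef classes of Nagata and Mumford. In view of \cite{MH}, we claim no novelty for the existence of degenerate examples without full support.

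The paper is arranged as follows. Section 1 fixes conventions. Section 2 treats extensions of stability conditions. In section 3 we construct the exceptional pair, and in section 4 we identify its two members. Theorem C is proved in section 5. Section 6 contains the examples on surfaces, and section 7 the proofs of Theorems A and B. The Appendix contains the geometric realization and a lemma on Grothendieck groups.

\section{Preliminaries}

We work over $\CC$. A {\it category} means a smooth, proper, idempotent complete pretriangulated dg category, and functors between categories are taken at the dg level. All such functors have left and right adjoints (see \cite{Or2} for this formalism). We write $\Vect$ for the bounded derived category of finite dimensional vector spaces, and $\fib$ for a cone shifted by $-1$.

Let $N(\cC)$ be the quotient of $K_0(\cC)$ by the kernel of the Euler form $\chi$. It is additive in semiorthogonal decompositions. If $\cC$ is of curve type, then $\chi$ is unimodular on $N(\cC)$, because this is so for a point and for a curve. Also, the kernel of $K_0(\cC)\to N(\cC)$ is then a sum of Jacobians, hence divisible. Therefore, if $D^b(Y)$ is of curve type, $N(D^b(Y))$ is the lattice of Chern characters in $H^*(Y,\QQ)$.

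Fix a classical generator $G$ of $\cC$. The {\it size} of an object is
\[
\|x\|=\sum_n\dim\Hom(G,x[n]).
\]
It is subadditive in triangles. By adjunction, every functor $T$ satisfies $\|Tx\|\le c\|x\|$ for some constant $c$. In particular, a set of objects of bounded size has only finitely many numerical classes. A {\it family} over a scheme $B$ of finite type is an object of $\cC\otimes\operatorname{Perf}(B)$. Functors send families to families. A set of objects is {\it bounded} if its members are fibers of one family. A bounded set has bounded size, by semicontinuity.

For a functor $T:\cC\to\cD$, let $(\cD\downarrow T)$ be the category of triples $(V,x,u)$ with $V\in\cD$, $x\in\cC$ and $u:V\to Tx$. The complex of morphisms from $(V,x,u)$ to $(V',x',u')$ is
\begin{equation}
\label{homs}
\fib\bigl(\RHom(V,V')\oplus\RHom(x,x')\to\RHom(V,Tx')\bigr),
\end{equation}
where the map is $(g,f)\mapsto u'g-T(f)u$. This category is smooth and proper. It contains $\cC$ as an admissible subcategory with right orthogonal $\cD$, and it has a projection $\pr(V,x,u)=x$ to $\cC$. Conversely, if $\cC\subset\cE$ is admissible, then $\cE\cong(\cC^\perp\downarrow T)$ for some $T$. Dually, $(T\downarrow\cD)$ consists of triples $(x,V,u:Tx\to V)$, and the last term of (\ref{homs}) is replaced by $\RHom(Tx,V')$.

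A stability condition $\sigma=(Z,\mathcal{P})$ is understood as in \cite[Definition 1.1]{Br1}. We call it {\it rational} if $Z$ factors through $N(\cC)$ and has values in $\QQ+i\QQ$. In this paper $N(\cC)$ always has finite rank, so that the image of such a $Z$ is discrete. Thus semistable objects are iterated extensions of stable ones.

The heart $\cA=\mathcal{P}((0,1])$ of a rational stability condition is noetherian (cf.\ \cite{AP}). Indeed, in an ascending chain of subobjects $\im Z$ is eventually constant. After dividing by one term, the chain lies in the maximal subobject of phase $1$, which has finite length. Conversely, a rational stability function on a noetherian heart of a bounded t-structure defines a stability condition \cite[Propositions 2.4 and 5.3]{Br1}.

The {\it slope} of a nonzero object of $\cA$ is $-\re Z/\im Z\in\QQ\cup\{+\infty\}$. Its {\it HN slopes} are the slopes of its Harder--Narasimhan factors. The {\it mass} $m(x)$ is the sum of the numbers $|Z|$ over the Harder--Narasimhan factors of $x$. It is subadditive in triangles \cite[Proposition 3.3]{Ik}.

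\begin{Definition}
Let $R\subset N(\cC)$ be a subgroup of $\ker Z$. We say that $\sigma$ has {\it support modulo} $R$ if for every linear form $\lambda$ on $N(\cC)$ vanishing on $R$ there is a constant $c$ with $|\lambda(x)|\le c\,m(x)$ for all $x$.
\end{Definition}

It is enough to check this for stable $x$. Every rational $\sigma$ has support modulo $\ker Z$. Full support means support modulo $0$.

\begin{Definition}
A functor $F:(\cC,\sigma)\to(\cC',\sigma')$ between categories with rational stability conditions is {\it tight} if $Z'\circ F=Z$, if $F$ sends stable objects to stable objects of the same phase, and if $\|x\|\le c\|Fx\|$ for some constant $c$.
\end{Definition}

A tight functor is t-exact and preserves Harder--Narasimhan filtrations. A composite of tight functors is tight.

\section{Extension of stability conditions}

In this section $\sigma$ is a rational stability condition on $\cC$ with heart $\cA$ and support modulo $R$.

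\begin{Lemma}
\label{vertex}
Let $T:\cC\to\Vect$ be a functor, and let $\zeta\in\QQ+i\QQ_{>0}$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $T$ is left t-exact, then $(\Vect\downarrow T)$ has a rational stability condition whose heart consists of the triples $(V,x,V\to H^0Tx)$, with $V$ a vector space and $x\in\cA$. Its central charge is $Z(x)+\zeta\dim V$.
\item If $T$ is right t-exact, the same holds for $(T\downarrow\Vect)$ and the triples $(x,V,H^0Tx\to V)$.
\end{enumerate}
In both cases the inclusion of $\cC$ is tight, $\pr$ is t-exact, and the new stability condition has support modulo $R$.
\end{Lemma}

\begin{proof}
We prove (i), since (ii) is similar. Define the t-structure componentwise. The orthogonality axiom follows from (\ref{homs}) and the left t-exactness of $T$. Truncations exist because the composite $\tau^{\le0}V\to Tx\to T\tau^{\ge1}x$ vanishes. The heart is as stated and it is noetherian, so we obtain a stability condition. The inclusion is tight because $\cA$ is a Serre subcategory of the new heart and $\pr$ is a retraction.

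For $y=(V,x,u)$ in the heart we have $\dim V\le m(y)/\im\zeta$. Subadditivity gives $m(x)\le m(y)+|\zeta|\dim V$. A linear form on $N(\cC)\oplus\ZZ$ which vanishes on $R$ is therefore bounded by a multiple of $m(y)$.
\end{proof}

We call (i) {\it adding a source} $s=(\CC,0,0)$, and (ii) {\it adding a sink} $t=(0,\CC,0)$. In the heart, $x$ is a subobject of $(V,x,u)$ and a quotient of $(x,V,u)$.

\begin{Lemma}
\label{extend}
Let $\cC\subset\cE$ be an admissible subcategory whose orthogonal is of curve type. Then $\cE$ has a rational stability condition with support modulo $R$ for which the inclusion is tight.
\end{Lemma}

\begin{proof}
By induction we may assume $\cE=(\cD\downarrow T)$, where $\cD$ is the derived category of a point or a curve. Let $G$ be a generator of $\cD$ and let $T^L$ be the left adjoint of $T$. As the t-structure on $\cC$ is bounded, there is an $n$ such that
\[
\Hom(G,Tx[j])=\Hom(T^LG,x[j])=0
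\]
for all $x\in\cA$ and $j<-n$. An object of $\cD$ is the sum of its shifted cohomology sheaves, so $T(\cA)\subset\cD^{\ge-n-1}$.

Give $\cD$ its standard rational stability condition, which has full support, and shift it so that $T(\cA)\subset\cD^{\ge1}$ for the shifted t-structure. The heart of the componentwise t-structure on $\cE$ is then the product of the two hearts. With the sum of the central charges, its stable objects are those of the two factors. The assertions follow.
\end{proof}

\section{Exceptional pairs}

In this section we prove the following.

\begin{Proposition}
\label{pair}
Let $\cC$ be of curve type, with a rational stability condition. Let $\kappa\in K_0(\cC)$ satisfy $Z(\kappa)=0$, and suppose that its image in $N(\cC)$ is primitive. After adding finitely many sources and sinks, there are exceptional objects $S$ and $S'$, stable of the same phase, such that
\[
[S]-[S']=\kappa,\qquad\RHom(S,S')=0,\qquad\Ext^1(S',S)=0.
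\]
\end{Proposition}

By a {\it pair} we mean two objects $E,E'$ of the heart with $[E]-[E']=\kappa$. Pairs exist, and $Z(E)=Z(E')\ne0$. A pair is {\it stable} if $E$ and $E'$ are stable of phase less than $1$. Put $P=E\oplus E'$. We use two operations on pairs.

To {\it cap} a pair, add a source by means of $T=\RHom(P,-)$. The objects of the new category are the maps $V\otimes P\to x$. The two projections $P\to E$ and $P\to E'$ give a new pair $(E^+,E'^+)$. The proper subobjects of $E^+$ are the subobjects of $E$, and similarly for $E'^+$.

To {\it cup} a pair, add a sink by means of $T=\RHom(-,P)^\vee$. The objects are now the maps $x\to V\otimes P$, and the two inclusions give a new pair $(E^-,E'^-)$. The proper quotients of $E^-$ are the quotients of $E$, and similarly for $E'^-$.

Any pair becomes stable after one cup with $Z(t)=n+i$ and $n\gg0$. A stable pair remains stable after a cap if the phase of $s$ is larger than that of $E$, and after a cup if the phase of $t$ is smaller. We always make such choices.

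\begin{Lemma}
\label{dual}
After finitely many caps and cups, there are a stable pair $(E,E')$, a left t-exact functor $\Phi$ and a right t-exact functor $\Psi$, both with values in $\Vect$, such that
\[
\Phi E=0,\quad\Phi E'=\CC,\qquad\Psi E=\CC,\quad\Psi E'=0,\qquad\Ext^1(E',E)=0.
\]
\end{Lemma}

\begin{proof}
(Step 1) Start with a stable pair. By unimodularity there is an object $G$ with $\chi(G,\kappa)=-1$. After an even shift of $G$, the functor $\Phi=\RHom(G,-)$ is left t-exact. We have $\chi(\Phi E')-\chi(\Phi E)=1$, and this will persist because we only extend $\Phi$ to larger categories.

Let $n$ be the top degree of $\Phi P$, and suppose $n\ge1$. Put $W=H^n(\Phi P)[-n]$ and choose a map $W\to\Phi P$ which is the identity on $H^n$. Cap the pair and extend $\Phi$ by
\[
\Phi^+(V\otimes P\to x)=\cone(V\otimes W\to V\otimes\Phi P\to\Phi x).
\]
Since $\Phi^+s=W[1]$ lies in degree $n-1\ge0$, the functor $\Phi^+$ is left t-exact. The maps $W\to\Phi E$ and $W\to\Phi E'$ are surjective on $H^n$. Hence $\Phi^+E^+$ and $\Phi^+E'^+$ lie in degrees less than $n$. By repeating this, we may assume that $\Phi E$ and $\Phi E'$ lie in degree $0$.

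(Step 2) The dimensions of $\Phi E$ and $\Phi E'$ are now $l$ and $l+1$ for some $l$. Choose a map $\Phi P\to W=\CC^l$ which is bijective on $\Phi E$ and surjective on $\Phi E'$. Cup the pair and put
\[
\Phi^-(x\to V\otimes P)=\fib(\Phi x\to V\otimes\Phi P\to V\otimes W).
\]
This is left t-exact since $\Phi^-t=W[-1]$. We have $\Phi^-E^-=0$ and $\Phi^-E'^-=\CC$.

(Step 3) The constructions of functors in Steps 1 and 2 involve only the t-structures. Passing to opposite categories and dual vector spaces interchanges caps with cups, and left with right t-exactness. Hence the same constructions, with the roles of $E$ and $E'$ exchanged, produce $\Psi$. At each of these further caps and cups we replace $\Phi$ by $\Phi\circ\pr$. This keeps the properties of $\Phi$, because $\pr$ is t-exact and sends the new pair to the old one.

(Step 4) Cap once more, and compose $\Phi$ and $\Psi$ with $\pr$. By (\ref{homs}),
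\begin{align*}
\RHom(E'^+,E^+)&=\fib\bigl(\CC\oplus\RHom(E',E)\to\RHom(E\oplus E',E)\bigr)\\
&\cong\fib\bigl(\CC\to\RHom(E,E)\bigr),
\end{align*}
where $1$ maps to $\id_E$. The first cohomology is $\End(E)/\CC$, which is zero since $E$ is stable.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pair}]
Take $E,E',\Phi,\Psi$ as in Lemma~\ref{dual}. Choose nonzero elements $\gamma\in\Phi E'$ and $\psi\in(\Psi E)^\vee$. Let $\epsilon>0$ be a rational number so small that $(1\pm i\epsilon)Z(E)$ lie in the open upper half plane.

First add a source $s$ with $Z(s)=(1+i\epsilon)Z(E)$, using the functor $\RHom(E,-)\oplus\Phi$. Put
\[
L=(\CC,E,(\id_E,0)),\qquad L'=(\CC,E',(0,\gamma)).
\]
Cancelling $\RHom(E,x)$ in (\ref{homs}) gives $\RHom(L,(V,x,u))\cong\fib(V\to\Phi x)$. Hence
\begin{equation}
\label{L}
\RHom(L,L)=\CC,\qquad\RHom(L,L')=0.
\end{equation}
Since $\Phi E=0$, formula (\ref{homs}) also gives
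\[
\RHom(L',L)\cong\RHom(E',E)\oplus\fib(\CC\to\RHom(E,E)).
\]
Thus $\Ext^1(L',L)=0$. Finally $\End(L')=\CC$, because $\End(E')=\CC$ and $\gamma\ne0$.

Next add a sink $t$ with $Z(t)=(1-i\epsilon)Z(E)$, using $T=\RHom(-,L')^\vee\oplus(\Psi\circ\pr)$. We have
\[
(TL)^\vee=(\Psi E)^\vee=\CC\psi,\qquad(TL')^\vee=\RHom(L',L').
\]
Put
\[
S=(L,\CC,\psi),\qquad S'=(L',\CC,\id_{L'}).
\]
Then $[S]-[S']=\kappa$. From (\ref{L}) and the dual of (\ref{homs}) we get
\begin{align*}
\RHom(S,S)&=\fib(\CC\oplus\CC\to\CC\psi)=\CC,\\
\RHom(S,S')&=\fib(0\oplus\CC\to\CC\psi)=0,\\
\RHom(S',S')&=\fib\bigl(\RHom(L',L')\oplus\CC\to\RHom(L',L')\bigr)=\CC.
\end{align*}
Since $\Psi E'=0$, we also get
\[
\RHom(S',S)\cong\RHom(L',L)\oplus\fib(\CC\to\RHom(L',L')).
\]
Hence $\Ext^1(S',S)=0$.

It remains to prove stability. Put $\theta=\im(Z/Z(E))$, so that $\theta(S)=\theta(S')=0$. A subobject $y$ of $S$ (resp.\ $S'$) is given by a subobject $E_1$ of $E$ (resp.\ $E'$) and multiplicities $a,b\in\{0,1\}$ of $s$ and $t$. We have
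\[
\theta(y)=\theta(E_1)+\epsilon(a-b).
\]
Here $\theta(E_1)\le0$, with equality only if $E_1$ is zero or the whole object.

For a subobject of $S$, the equality $a=1$ forces $E_1=E$, and $E_1=E$ forces $b=1$ because $\psi\ne0$. For a nonzero subobject of $S'$ we have $b=1$, because the structure map is $\id_{L'}$. Also, $a=1$ forces $E_1\ne0$ because $\gamma\ne0$. In both cases $\theta(y)<0$ for every proper nonzero subobject $y$.
\end{proof}

\section{Identification of stable objects}

\begin{Proposition}
\label{identify}
Let $\sigma$ be a rational stability condition on $\cC$ with support modulo $R$. Let $S,S'$ be exceptional objects, stable of the same phase, with $\RHom(S,S')=0$ and $\Ext^1(S',S)=0$. Suppose that the numerical class of $[S]-[S']$ lies in $R$. Then there is a tight functor $F:(\cC,\sigma)\to(\cC',\sigma')$ such that:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
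\item $FS\cong FS'$, and $F$ identifies $N(\cC')$ with $N(\cC)/\ZZ([S]-[S'])$;
\item $\sigma'$ has support modulo $F(R)$;
\item $\cC$ and $\cC'$ are admissible subcategories of one category, and each has orthogonal generated by an exceptional collection.
\end{enumerate}
\end{Proposition}

The proof occupies the rest of this section. We may multiply $Z$ by a nonzero element of $\QQ+i\QQ$, shift the phases accordingly, and undo this at the end. Thus we assume that $\im Z$ has integer values and that $S,S'$ have phase $1$. Write $Z(S)=Z(S')=-a$, where $a>0$.

The objects $S,S'$ are now simple in the heart $\cA$. There are no extensions between them and no self-extensions. Hence their finite direct sums form a {\it semisimple} Serre subcategory $\cS_0\subset\cA$. The admissible subcategory $\cS$ generated by $S,S'$ consists of the objects with cohomology in $\cS_0$. The functor
\[
U=\RHom(S,-)\oplus\RHom(-,S')^\vee:\cS\longrightarrow\Vect
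\]
sends both $S$ and $S'$ to $\CC$, and so it is t-exact.

Write $\cC=(\cS\downarrow\Theta)$, where $\cB={}^\perp\cS$ and $\Theta:\cB\to\cS$. We define
\[
\cC'=(\Vect\downarrow U\Theta),\qquad F(V,b,u)=(UV,b,Uu),\qquad e=FS\cong FS'.
\]
Assertion (i) is clear. For (iii), take the category $(\cS\times\Vect\downarrow(\Theta,U\Theta))$. It contains $\cC$ with orthogonal $\Vect$, and $\cC'$ with orthogonal $\cS$. The two summands of $U$ are the projections for the exceptional pair, so $\|V\|\le c\|UV\|$. It follows that $\|x\|\le c'\|Fx\|$.

The category $\cC$ is a recollement of $\cS$ and $\cB$, with
\begin{gather*}
i^*(V,b,u)=V,\qquad i^!(V,b,u)=\fib(u),\qquad j^*(V,b,u)=b,\\
i_*V=(V,0,0),\qquad j_!b=(0,b,0),\qquad j_*b=(\Theta b,b,\id).
\end{gather*}
The same formulas make $\cC'$ a recollement of $\Vect$ and $\cB$, and we use the same letters. The functor $F$ commutes with $j_!,j^*,j_*$, and it commutes with $i^*,i_*,i^!$ through $U$.

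\begin{Lemma}
\label{glued}
The t-structure of $\cC$ is glued from that of $\cS$ and a bounded t-structure on $\cB$.
\end{Lemma}

\begin{proof}
By \cite[Proposition 1.4.12]{BBD}, a t-structure is obtained by gluing if and only if $j_!j^*$ is right t-exact. Let $x\in\cC^{\le0}$. Then $i^*x\in\cS^{\le0}$ by adjunction. The cokernel $w$ of $H^0x\to H^0i^*x$ lies in $\cS_0$, and the composite $x\to i^*x\to w$ is zero. By adjunction $i^*x\to w$ is zero, so $w=0$. Hence $j_!j^*x=\fib(x\to i^*x)$ lies in $\cC^{\le0}$. The t-structure on $\cB$ is bounded because $j^*$ is t-exact and essentially surjective.
\end{proof}

Give $\cC'$ the t-structure glued from this one on $\cB$ and the standard one on $\Vect$. It is bounded, and $F$ is t-exact. Let $\cA'$ be its heart. For $q$ in the heart of $\cB$ put
\[
M(q)=H^0j_*q\in\cA,\qquad M_0(q)=\operatorname{image}(H^0j_!q\to H^0j_*q)\in\cA.
\]
The corresponding objects of $\cA'$ are $FM(q)$ and $FM_0(q)$.

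We recall some facts from \cite[1.4.16--1.4.26]{BBD}. The functor $j^*$ is exact on $\cA$ with kernel $\cS_0$. Its right adjoint is $M$, and $j^*M=\id$. If $x\in\cA$ has no nonzero subobject in $\cS_0$ and $q=j^*x$, then $M_0(q)\subset x\subset M(q)$, with quotients in $\cS_0$. The simple objects of $\cA$ are $S$, $S'$ and the $M_0(q)$ with $q$ simple. The same facts hold in $\cA'$, with $\cS_0$ replaced by the direct sums of copies of $e$.

\begin{Lemma}
\label{tight}
The heart $\cA'$ and the homomorphism $Z'$ with $Z'\circ F=Z$ define a rational stability condition $\sigma'$, and $F$ is tight.
\end{Lemma}

\begin{proof}
Every $y\in\cA'$ has a finite filtration whose factors are $FM_0(j^*y)$ and copies of $e$. Hence $Z'$ is a stability function.

The heart of $\cB$ is noetherian, because $M$ is left exact and $j^*M=\id$. So for an ascending chain $y_n\subset y$ in $\cA'$, the chain $j^*y_n$ is constant for $n\ge n_0$. The quotients $y_n/y_{n_0}$ then lie in $H^0i^!(y/y_{n_0})$, which has finite length. Thus $\cA'$ is noetherian, and $\sigma'$ exists.

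The stable objects of phase $1$ are the simple objects with $\im Z=0$, and $F$ preserves simple objects. Let $x\in\cA$ be stable of phase less than $1$, and put $q=j^*x$. Then $x\subset M(q)$. Take a nonzero subobject $y\subset Fx$, and put
\[
q_1=j^*y\subset q,\qquad x_1=x\cap M(q_1).
\]
The map $y\to FM(q/q_1)$ is zero by adjunction. Hence $y\subset FM(q_1)$, and so $y\subset Fx_1$. As $j^*x_1=q_1$, the quotient $Fx_1/y$ is a sum of copies of $e$. Therefore the phase of $y$ is at most that of $x_1$, which is at most that of $x$. Equality in both places forces $y=Fx_1$ and $x_1=x$. Thus $Fx$ is stable.
\end{proof}

A stable object of $\cC'$ need not lie in the image of $F$. We show that it can be compared with an object of $\cC$ of controlled mass.

\begin{Lemma}
\label{support}
Let $y\in\cA'$ be stable, and put $r=\im Z'(y)$. There exist $x\in\cA$ and an integer $n$ such that
\[
[y]=[Fx]-n[e],\qquad0\le n\le r,\qquad m(x)\le(2+a)|Z'(y)|.
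\]
\end{Lemma}

\begin{proof}
If $y$ has phase $1$, it is simple. Then $y\cong Fx$ for a simple object $x$, and we take $n=0$.

Suppose that $y$ has finite slope $\mu$. Put $M_0=M_0(j^*y)$ and $M=M(j^*y)$. Then $FM_0\subset y\subset FM$, and $FM/y$ is a sum of copies of $e$. Since $F$ preserves Harder--Narasimhan filtrations, all HN slopes of $M_0$ are at most $\mu$, and all HN slopes of $M$ are at least $\mu$. The object $M/M_0$ is semisimple of finite length. Choose $x$ minimal among the objects between $M_0$ and $M$ whose HN slopes are at least $\mu$.

We claim that the HN slopes of $x$ are at most $\mu+a$. Let $x_1\subset x$ be the part of its Harder--Narasimhan filtration with slopes greater than $\mu+a$, and suppose $x_1\ne0$. Then $x_1\not\subset M_0$. Since $x/M_0$ is semisimple, it has a simple quotient onto which $x_1$ surjects. Let $x'$ be the kernel of the map from $x$ to this simple quotient, and put $x_1'=x_1\cap x'$. Then $x'/x_1'\cong x/x_1$ has HN slopes at least $\mu$.

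Let $w$ be a quotient of $x_1'$ of finite slope, so that $\im Z(w)\ge1$. The quotient $\tilde{w}=x_1/\ker(x_1'\to w)$ of $x_1$ has slope greater than $\mu+a$, and $Z(\tilde{w})=Z(w)-a$. So the slope of $w$ is greater than $\mu+a-a/\im Z(w)\ge\mu$. Hence the HN slopes of $x_1'$, and therefore those of $x'$, are at least $\mu$. This contradicts the minimality of $x$ and proves the claim.

Now $\im Z(x)=r$, and all HN slopes of $x$ lie in $[\mu,\mu+a]$. Thus
\[
m(x)\le r(1+|\mu|+a)\le(2+a)|Z'(y)|.
\]
Both $Fx$ and $y$ lie between $FM_0$ and $FM$, so $[Fx]-[y]=n[e]$ for some $n$. Comparing slopes gives $0\le na\le ra$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{identify}]
Only (ii) remains. Let $\lambda$ be a linear form on $N(\cC')$ vanishing on $F(R)$. Then $|\lambda(Fx)|\le c\,m(x)$ for all $x\in\cC$. By Lemma~\ref{support},
\[
|\lambda(y)|\le\bigl(c(2+a)+|\lambda(e)|\bigr)|Z'(y)|
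\]
for every stable $y$.
\end{proof}

\section{Full support}

\begin{Theorem}
\label{main}
Let $\cC$ be of curve type, with a rational stability condition $\sigma$. Let $\kappa_1,\ldots,\kappa_n\in K_0(\cC)$ map to a basis of $\ker Z\subset N(\cC)$. Then there is a tight functor $F:(\cC,\sigma)\to(\cE,\sigma_\cE)$ such that $\sigma_\cE$ has full support and $F\kappa_j=0$ in $K_0(\cE)$ for all $j$. Moreover, $\cE$ has an admissible subcategory equivalent to $\cC$ whose orthogonal is generated by an exceptional collection.
\end{Theorem}

\begin{proof}
We prove the assertion for any saturated subgroup $R$ such that $\sigma$ has support modulo $R$, with the $\kappa_j$ mapping to a basis of $R$. The theorem is the case $R=\ker Z$. We use induction on $n$. For $n=0$ there is nothing to prove.

Apply Proposition~\ref{pair} to $\kappa_1$. By Lemma~\ref{vertex}, the inclusion of $\cC$ in the enlarged category $\tilde{\cC}$ is tight, and support modulo $R$ persists. Apply Proposition~\ref{identify} to obtain $\tilde{\cC}\to\cC'$. Let $\cC_1$ be the category in part (iii) of that proposition. Extend the stability condition from $\cC'$ to $\cC_1$ by Lemma~\ref{extend}.

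The composite $\cC\to\tilde{\cC}\to\cC'\to\cC_1$ is tight and kills $\kappa_1$. It makes $N(\cC)/\ZZ\kappa_1$ a direct summand of $N(\cC_1)$. Hence the image $R_1$ of $R$ is saturated, and the images of $\kappa_2,\ldots,\kappa_n$ form a basis of it. The stability condition on $\cC_1$ has support modulo $R_1$.

By the other embedding $\cC\subset\tilde{\cC}\subset\cC_1$, the category $\cC_1$ is obtained from $\cC$ by adjoining an exceptional collection. In particular it is of curve type, and the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Apply Theorem~\ref{main} to $D^b(X)$. By Proposition~\ref{realize}, the category $\cE$ is admissible in $D^b(Y)$, with orthogonal of curve type, for a variety $Y$ of the required kind. Extend $\sigma_\cE$ to $D^b(Y)$ by Lemma~\ref{extend}. The composite $D^b(X)\to\cE\to D^b(Y)$ is tight, which gives (i) and (iii). It kills $\ker Z$ in the numerical Grothendieck group, which gives (ii).
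\end{proof}

\section{The surfaces of Nagata and Mumford}

Let $X$ be a smooth projective surface and let $H$ be a divisor with $H\cdot C>0$ for every curve $C\subset X$. We do not assume that $H$ is ample. Put
\[
d=H\cdot\ch_1,\qquad Z=\ch_0-\ch_2+id.
\]
Since $H$ is nef and integral, torsion-free sheaves have Harder--Narasimhan filtrations for $\mu_H=d/\ch_0$. Let $\mathcal{T}$ consist of the sheaves all of whose nonzero torsion-free quotients have $d>0$. Let $\mathcal{F}$ consist of the torsion-free sheaves all of whose subsheaves have $d\le0$. Let $\cA_H$ be the tilted heart, that is, the extension closure of $\mathcal{T}$ and $\mathcal{F}[1]$. The usual argument (\cite{Br2}, \cite{AB}) applies, and we include it for completeness.

\begin{Proposition}
\label{surface}
The pair $(Z,\cA_H)$ defines a rational stability condition $\sigma_H$ on $D^b(X)$. Every torsion-free sheaf of rank one with $d=1$ is $\sigma_H$-stable.
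\end{Proposition}

\begin{proof}
We have $d\ge0$ on $\cA_H$. If $d(x)=0$, then $\mathcal{H}^0x$ has finite length, because $H$ is positive on curves. Also, $E=\mathcal{H}^{-1}x$ is zero or $\mu_H$-semistable with $d(E)=0$.

By the Hodge index theorem, $H\cdot\xi>0$ for every class $\xi$ in the open positive cone of $X$. In particular $\ch_1(E)^2\le0$. By Bogomolov's theorem \cite[Theorem 7.3.3]{HL}, a torsion-free sheaf $E$ of negative discriminant has a subsheaf $E_1$ such that $\ch_1(E_1)/\ch_0(E_1)-\ch_1(E)/\ch_0(E)$ lies in that cone. This would contradict semistability. So
\[
2\ch_0(E)\ch_2(E)\le\ch_1(E)^2\le0.
\]
Thus $Z(x)<0$ unless $x=0$, and $Z$ is a stability function.

Let $x_n\subset x$ be an ascending chain in $\cA_H$. After dividing by one term we may assume $d(x_n)=0$. The subsheaves $\mathcal{H}^{-1}x_n\subset\mathcal{H}^{-1}x$ stabilize, so after another division the $x_n$ are sheaves of finite length. Consider the exact sequence
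\[
0\to\mathcal{H}^{-1}x\to\mathcal{H}^{-1}(x/x_n)\to x_n\to\mathcal{H}^0x.
\]
Its second sheaf is torsion-free, so it lies in the double dual of the first. The image of $x_n$ lies in the largest subsheaf of finite length of $\mathcal{H}^0x$. Hence the lengths of the $x_n$ are bounded, and $\cA_H$ is noetherian.

A torsion-free sheaf $x$ of rank one with $d=1$ lies in $\mathcal{T}$, and receives no nonzero map from an object of $\cA_H$ with $d=0$. So every proper nonzero subobject has $d=1$, and the quotient has phase $1$. Hence $x$ is stable.
\end{proof}

\begin{Example}
\label{nagata}
Let $X$ be the blow-up of $\PP^2$ at sixteen very general points. Let $\ell$ be the pullback of a line and let $E_1,\ldots,E_{16}$ be the exceptional curves. In his work on Hilbert's fourteenth problem \cite{Na1}, Nagata showed that $H=4\ell-\sum E_j$ is positive on every curve. We have $H^2=0$, and $X$ has a full exceptional collection.
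\end{Example}

\begin{Example}
\label{mumford}
On a curve of genus two there is a vector bundle of rank two and degree zero whose symmetric powers are all stable. Let $X$ be its projectivization, $H$ the tautological class and $f$ a fiber. Then $H^2=0$ and $H\cdot f=1$. By Mumford, $H$ is positive on every curve \cite[Chapter I, 10.5 and 10.6]{Ha}. A ruled surface over a curve of genus $g$ has a section $C$ with $C^2\le g$ \cite{Na2}. If $C\equiv H+bf$, then $C^2=2b$ and $b=H\cdot C>0$. So our surface has a section $C\equiv H+f$.
\end{Example}

\section{Application to moduli of complexes}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $X$ and $H$ be as in Example~\ref{nagata}. Let $W_m\subset X$ consist of $m$ points, and put $x_m=\mathcal{I}_{W_m}(E_1+mH)$. Then $d(x_m)=1$ and $\ch_2(x_m)=-1/2$. By Proposition~\ref{surface}, the $x_m$ are stable objects of $\cA_H$ with the same central charge. Their numerical classes are distinct, so $\|x_m\|\to\infty$.

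Apply Theorem~\ref{C} to $\sigma_H$, and put $\sigma=\sigma_Y$. The objects $Fx_m$ are $\sigma$-stable with the same phase and Chern character, and $\|Fx_m\|\to\infty$. Thus they are unbounded.

Let $\tau$ lie in the connected component of $\sigma$ in the space of stability conditions with full support. It is at finite distance from $\sigma$ for the metric of \cite[Proposition 8.1]{Br1}. So the $\tau$-masses of the $Fx_m$ are bounded, and so are the phases of their Harder--Narasimhan factors. By the support property, the number of these factors is bounded, and only finitely many classes and phases occur. Since size is subadditive, the factors of some one class and phase have unbounded size.
\end{proof}

We turn to Theorem~\ref{B}. The idea is to construct families which exchange two sheaves $y$ and $y'$ on Mumford's surface, and to apply a functor which makes their classes equal. The exchange can then be repeated indefinitely.

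For an exact sequence $0\to x'\to x\stackrel{p}{\to}x''\to0$ in a heart, the {\it extension family} is the family over $\mathbb{A}^1$ with fibers
\[
\ker\bigl((p,-\lambda):x\oplus x''\to x''\bigr),\qquad\lambda\in\mathbb{A}^1.
\]
Its fiber at $0$ is $x'\oplus x''$ and its fiber at $1$ is $x$. Every fiber is an extension of $x''$ by $x'$, and the family maps to the constant family $x\oplus x''$ injectively on fibers.

\begin{proof}[Proof of Theorem~\ref{B}]
(Step 1) Let $X,H,f,C$ be as in Example~\ref{mumford}. Let $y$ be a line bundle of degree one on $C$, and put $y'=\OO_f$. As sheaves on $X$ they have Chern characters $(0,C,0)$ and $(0,f,0)$. Hence $\kappa_1=[y]-[y']$ satisfies $Z(\kappa_1)=0$. Its numerical class $(0,H,0)$ is primitive since $H\cdot f=1$.

For $m\ge2$ put $D_m=f+m(C-f)$. Then $H\cdot D_m=1$ and $D_m^2=2m$. The divisor $D_m+C$ has degree $m+3$ on $C$ and degree $m+1$ on $f$. The linear system of $\OO_C(D_m+C)\otimes y^{-1}$ has degree $m+2\ge4$, so it is free. Choose a reduced member $W_m$ disjoint from $f$. Choose also a set $W_m'\subset f\setminus C$ of $m+1$ points. Put
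\[
x_m=\mathcal{I}_{W_m'}(D_m),\qquad x_m'=\mathcal{I}_{W_m}(D_{m+1}),\qquad c_m=\mathcal{I}_{W_m\cup W_m'}(D_m+C).
\]
Restriction to $C$ and to $f$ gives exact sequences of sheaves in $\mathcal{T}$,
\begin{equation}
\label{two}
0\to x_m\to c_m\to y\to0,\qquad0\to x_m'\to c_m\to y'\to0.
\end{equation}
The sheaves $x_m$ and $x_m'$ have central charge $2+i$, so they are stable of slope $-2$.

(Step 2) Complete $\kappa_1$ to a list as in Theorem~\ref{main}, and let $F:D^b(X)\to\cE$ be the resulting tight functor. The objects $Fy$ and $Fy'$ have the same class in the Grothendieck group of the heart of $\cE$. By Lemma~\ref{heller} there are objects $u,v,w$ of this heart such that $z=Fy\oplus w$ and $z'=Fy'\oplus w$ are both extensions of $v$ by $u$.

Choose a rational number $\mu<-2$ which is smaller than all HN slopes of $Fy,Fy',u,v,w$. Choose $n$ with $-2-n<\mu$, and distinct points $p_1,\ldots,p_n$ of $X\setminus(C\cup f)$. Put
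\[
Q=\OO_{p_1}\oplus\cdots\oplus\OO_{p_n},\qquad I=FQ\oplus z\oplus z'\oplus v.
\]
These choices do not depend on $m$. Call a map $\alpha:c\to I$ in the heart {\it good} if all HN slopes of $c$ are greater than $\mu$ and all HN slopes of $\ker\alpha$ are less than $\mu$.

(Step 3) For each $m$ we have a chain of five families over irreducible varieties:
\begin{align*}
Fx_m\oplus z\ &\sim\ Fc_m\oplus w\ \sim\ Fx_m'\oplus z'\ \sim\ Fx_{m+1}\oplus z'\\
&\sim\ Fx_{m+1}\oplus u\oplus v\ \sim\ Fx_{m+1}\oplus z.
\end{align*}
The first two are obtained from the extension families of (\ref{two}). The third is obtained by moving $W_m$ to $W_{m+1}'$ in the variety of $m+2$ distinct points of $X\setminus\{p_1,\ldots,p_n\}$. The last two are obtained from the extension families of $z'$ and $z$.

Each of these families has a map to the constant family $I$ which is good on every fiber. For the component in $FQ$, use restriction to the points $p_j$. In the first two families this is applied to $c_m$, and in the other three to the subsheaves of $\OO_X(D_{m+1})$. For the remaining components, use the evident maps to $z$, $z'$, $z'$, $z'\oplus v$ and $z\oplus v$ respectively.

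Let us check goodness. Every fiber is an iterated extension of objects among $Fy,Fy',u,v,w$ and of one object $Fx$, where $x$ is torsion-free of rank one with $Z(x)=2+i$. So its HN slopes are greater than $\mu$. The kernel of its map to $I$ is $F\ker(x\to Q)$, and $x\to Q$ is a surjection of sheaves. By Proposition~\ref{surface} and tightness, this kernel is stable of slope $-2-n<\mu$.

(Step 4) All the fibers in Step 3, for all $m$, have the same central charge $Z_0$. Add a sink $t$ to $\cE$ by means of $\RHom(-,I\oplus I)^\vee$. Choose $Z(t)$ with imaginary part $1$ and such that $Z_0+Z(t)$ has slope $\mu$. Let $\cE'$ be the new category. Its stability condition has full support by Lemma~\ref{vertex}.

An object $c$ of the heart of $\cE$ with $Z(c)=Z_0$, together with two maps $\alpha,\beta:c\to I$, defines an object $(c;\alpha,\beta)$ of $\cE'$ of slope $\mu$, in which $t$ has multiplicity one. It is stable if $\alpha$ or $\beta$ is good. Indeed, a nonzero subobject which does not contain $t$ lies in $\ker\alpha\cap\ker\beta$, and so has slope less than $\mu$. The quotient by a proper subobject which contains $t$ is a quotient of $c$, and so has slope greater than $\mu$.

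Thus each family of Step 3 gives a family of stable objects $(c;\alpha,0)$. Consecutive families may give different good maps $\alpha,\beta$ on their common fiber $c$. We join the resulting objects by four affine lines of stable objects, each obtained by scaling one of the two maps:
\[
(c;\alpha,0)\sim(c;\alpha,\beta)\sim(c;0,\beta)\sim(c;\beta,\beta)\sim(c;\beta,0).
\]
Choose a good map $\alpha_m$ on $Fx_m\oplus z$, and put $P_m=(Fx_m\oplus z;\alpha_m,0)$. Any two of the $P_m$ are joined by a finite chain of families of stable objects.

The numerical classes of the $x_m$ are distinct, so $\|x_m\|\to\infty$. By tightness $\|Fx_m\|\to\infty$. Since $Fx_m$ is a summand of $\pr(P_m)$, we get $\|P_m\|\to\infty$. Finally, Proposition~\ref{realize} and Lemma~\ref{extend} give a tight functor from $\cE'$ to some $D^b(Y)$ equipped with a stability condition with full support. The images of the $P_m$ have the required properties.
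\end{proof}

\begin{Remark}
The objects in Theorems A and B are simple and have no negative self-extensions. So they lie in the open substack of the stack of complexes which is a $\mathbb{G}_m$-gerbe over an algebraic space \cite{Lie}, and they are stable points in the sense of \cite{Iw}. Theorem B shows that $\cM_\sigma(v)$ need not be a disjoint union of stacks of finite type. In particular, it need not have a good moduli space with proper connected components.
\end{Remark}

\begin{Remark}
Our varieties $Y$ have large dimension, and we have not tried to minimize it. The results do not decide the conjecture of Piyaratne and Toda on a prescribed variety, for example a Calabi--Yau threefold.
\end{Remark}

\section*{Appendix}
\renewcommand{\theTheorem}{A.\arabic{Theorem}}
\setcounter{Theorem}{0}

{\it Geometric realization}. Orlov \cite{Or2} proved that gluings of derived categories of smooth projective varieties embed in such derived categories. We also need to control the orthogonal of the embedding, and so we give a proof in our case.

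\begin{Proposition}
\label{realize}
Let $X$ be a smooth projective variety with $D^b(X)$ of curve type. Suppose that $\cE$ contains $D^b(X)$ as an admissible subcategory whose orthogonal is generated by an exceptional collection. Then $\cE$ is equivalent to an admissible subcategory of $D^b(Y)$ with orthogonal of curve type, where $Y$ is the blow-up of a projective space along a smooth subvariety. If $X$ has a full exceptional collection, then so has $Y$.
\end{Proposition}

\begin{proof}
We may assume that the exceptional collection is not empty, by replacing $\cE$ with $\cE\times\Vect$. We adjoin its objects one at a time. So let $\cC\subset D^b(Y_0)$ be admissible with orthogonal of curve type, and consider $(\Vect\downarrow T)$ for a functor $T:\cC\to\Vect$. Write $T=R\Gamma(Y_0,K\otimes-)$, where $K$ is a bounded complex of vector bundles. Shifting $K$ does not change the category $(\Vect\downarrow T)$.

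First we reduce to the case of one vector bundle. Suppose that $K$ lies in degrees $0,\ldots,l$ with $l\ge1$. Pull it back to $Y_0\times\PP^1$, and add $K^l\boxtimes\OO(-1)^{\oplus2}$ in degree $l-1$, mapping onto the last term. This does not change the direct image on $Y_0$. The last differential is now surjective, so the complex can be shortened. By repetition we get a vector bundle $\tilde{K}$ on $Y_1=Y_0\times(\PP^1)^l$ whose derived direct image is $K$. We may assume $l\ge1$ and, after adding a summand with zero direct image, $\tilde{K}\ne0$.

Let $Y_2\to Y_1$ be the projective bundle on which $\OO(1)$ has direct image $\tilde{K}$, and let $q:Y_2\to Y_0$ be the projection. Choose a line bundle $L$ pulled back from $Y_1$ such that $\OO(1)\otimes L$ is very ample, and use it to embed $Y_2\subset\PP^n$ in codimension at least two. Let $\pi:Y\to\PP^n$ be the blow-up along $Y_2$. Let $j:D\to Y$ be its exceptional divisor, with projection $p:D\to Y_2$. Put
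\[
s=\pi^*\OO_{\PP^n}(-1),\qquad\iota(x)=j_*p^*(q^*x\otimes L^{-1}).
\]
By the projective bundle and blow-up formulas \cite{Or1}, $\iota$ is fully faithful. Moreover, $D^b(Y)$ has a semiorthogonal decomposition into exceptional objects and copies of $D^b(Y_0)$, in which $s$ precedes $\iota D^b(Y_0)$. Adjunction gives
\[
\RHom(s,\iota x)\cong R\Gamma(Y_2,q^*x\otimes\OO(1))\cong R\Gamma(Y_0,K\otimes x).
\]
Hence $s$ and $\iota\cC$ generate an admissible subcategory equivalent to $(\Vect\downarrow T)$. By mutating the other components we see that its orthogonal is of curve type. The same decomposition shows that $Y$ has a full exceptional collection if $Y_0$ has one.
\end{proof}

{\it Grothendieck groups}. The following lemma is due to Heller \cite{He}.

\begin{Lemma}
\label{heller}
Let $y,y'$ be objects of an abelian category with the same class in $K_0$. Then there are objects $u,v,w$ such that $y\oplus w$ and $y'\oplus w$ are both extensions of $v$ by $u$.
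\end{Lemma}

\begin{proof}
Write $y-y'$ as a difference of two sums of defining relations of $K_0$, and take direct sums. We obtain exact sequences $0\to a\to b\to c\to0$ and $0\to a'\to b'\to c'\to0$ with
\[
y\oplus a\oplus c\oplus b'\cong y'\oplus b\oplus a'\oplus c'.
\]
Let $w$ be this object, and put $u=y\oplus y'\oplus a\oplus a'$ and $v=c\oplus c'$.
\end{proof}

\end{document}
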